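# Deterministic counting of colourings of $G(n,d/n)$ up to the condensation threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $k\ge3$ and every $d$ below the condensation threshold $d_{\rm cond}(k)\sim 2k\log k$, we give a deterministic fully polynomial approximation scheme (FPTAS) for the number of $k$-colourings of $G(n,d/n)$. Thus $(1+o_d(1))\,d/(2\log d)$ colours suffice, which is asymptotically the chromatic number. The best previous FPTAS needed $(2+o_d(1))d$ colours. Our algorithm reaches relative error $\varepsilon$ in time $n(\varepsilon\delta)^{-O(1)}$ and fails with probability at most $\delta+n^{-\omega(1)}$ over the graph. As a by-product we determine, throughout this range, the asymptotic probability that $G(n,d/n)$ is not $k$-colourable.

## 1. Introduction

Fix $k\ge3$ and $d>0$, and let $G=G(n,d/n)$. Write $Z(G)$ for the number of proper $k$-colourings and $e(G)$ for the number of edges. We use two published facts about the condensation threshold $d_{\rm cond}=d_{\rm cond}(k)$.

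**Fact A** (Coja-Oghlan, Krzakala, Perkins, Zdeborová [10, Theorem 1.2]). For $d<d_{\rm cond}$,
$$\tfrac1n\log Z(G)\to\log k+\tfrac d2\log(1-1/k)\quad\text{in probability.}$$
This fails for every $d>d_{\rm cond}$.

**Fact B** (the Kesten–Stigum bound; Coja-Oghlan, Kapetanopoulos, Müller [9, §2.3]). $d_{\rm cond}(k)\le(k-1)^2$.

It is known that $d_{\rm cond}(k)\ge2(k-1)\log(k-1)$ [2, 10] and that $d_{\rm cond}(k)=(2k-1)\log k-2\log2+o_k(1)$ [4].

### 1.1 Previous results

The main algorithmic results for $G(n,d/n)$ are as follows. Here $\eta>0$ is arbitrary and $d$ is large.

| Work | Colours | Guarantee |
|---|---|---|
| Efthymiou [11] | $k\ge(2+\eta)d$, later $(1+\eta)d$ | deterministic, $\log Z$ within a factor $1\pm n^{-\Omega(1)}$ |
| Yin and Zhang [18] | $k>3d+4$ | FPTAS for $Z$ |
| Li and Yang [15] | $k\ge(2+\eta)d$ | FPTAS for $Z$ |
| Galanis and Zhang [13] | $k\ge d/\log d$ | randomised approximate sampling |

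For $d<d_{\rm cond}$, small subgraph conditioning gives the limit law of $Z(G)/(k^n(1-1/k)^{e(G)})$ in terms of short cycles [3, 17, 9]. This already approximates $\log Z$ well. It gives no rate of convergence, and so does not give an FPTAS.

For random *regular* graphs, Chen, Wang and Zhang [7] recently proved zero-freeness up to the corresponding threshold. They obtain an FPTAS with running time $(n/\varepsilon)^{O(1)}$ and failure probability $o(1)$. Their theorem does not cover $G(n,d/n)$.

### 1.2 New results

From now on $k\ge3$ and $0<d<d_{\rm cond}(k)$ are fixed, and $h=k-1$. Constants and algorithms may depend on $k$ and $d$. We write $n^{-\omega(1)}$ for a function of $n$ that is $O(n^{-b})$ for every fixed $b$. The parameters $\varepsilon,\delta\le1/2$ are reciprocals of integers. Time is measured on a RAM with words of $O(\log(n/\varepsilon\delta))$ bits.

**Theorem 1.**

(a) *There are a constant $C$ and a deterministic algorithm that, given an $n$-vertex graph, $\varepsilon$ and $\delta$, outputs a rational $y$ in time $n(\varepsilon\delta)^{-C}$, with the following guarantee. For each $\delta$, with probability at least $1-\delta-n^{-\omega(1)}$ over $G$, simultaneously for all $\varepsilon$,*
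$$(1-\varepsilon)Z(G)\le k^n(1-1/k)^{e(G)}\,y\le(1+\varepsilon)Z(G).$$

(b) *Fix $s$ and $b$. There is a deterministic algorithm running in time $(n/\varepsilon)^{O(1)}$ such that the following holds with probability $1-O(n^{-b})$. If $G$ is $k$-colourable, then for every set of at most $s$ vertices and every $\varepsilon$, the algorithm computes the joint law of their colours in a uniform $k$-colouring to additive error $\varepsilon$.*

Taking $\delta=n^{-b}$ in (a) gives an FPTAS whose failure probability is any prescribed inverse polynomial. The guarantee includes the rare graphs with $Z(G)=0$.

The range is nearly complete. For $d>(2k-1)\log k$, the first moment shows that $Z(G)=0$ with high probability. Since $d_{\rm cond}(k')\ge2k\log k$ for all $k'>k$, **for each $d$ at most one value of $k$ is covered neither by Theorem 1 nor by the answer $0$**. For large $k$, the uncovered values of $d$ lie in an interval of length $2\log2-1+o_k(1)$ [4, 8]. We claim nothing there. The algorithm does not find or sample colourings.

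The proof also gives a quantitative form of the short-cycle description of $Z$.

**Theorem 2.** *There are $a,a_0>0$ with the following property. Let $L=\lfloor a_0\log n\rfloor$, and let $H$ be the spanning subgraph of $G$ formed by the edges that lie on cycles of length at most $L$. With probability $1-n^{-\omega(1)}$,*
$$Z(G)=(1\pm n^{-a})\,\kappa_L\,(1-1/k)^{e(G)-e(H)}\,Z(H),$$
*where*
$$\kappa_L=\Big(1+\frac dh\Big)^{-h/2}\exp\Big(-\frac h2\sum_{\ell=1}^L\frac{(-d/h)^\ell}{\ell}\Big).$$

**Corollary 3.**
$$\Pr[G\text{ is not }k\text{-colourable}]=\big(1+O(1/n)\big)\,\frac{d^{\binom{k+1}2}}{(k+1)!}\;n^{-(k+1)(k-2)/2}.$$

So, all the way to condensation, the dominant obstruction to colouring is a copy of $K_{k+1}$.

### 1.3 The main estimate

For colours $x,x'\in[k]$, put $\psi(x,x')=1/h$ if $x\ne x'$, and $\psi(x,x)=-1$. For $\sigma\in[k]^n$ and a pair of vertices $e=(i,i')$, put $\psi_e(\sigma)=\psi(\sigma_i,\sigma_{i'})$.

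The brackets $\langle\cdot\rangle$ denote the average over independent uniform assignments in $[k]^n$. The symbols $\mathbb E$ and $\Pr$ refer to random edges. For $\Phi:[k]^n\to[0,1]$ define
$$P_G^\Phi(z)=\Big\langle\Phi(\sigma)\prod_{e\in E(G)}(1+z\psi_e(\sigma))\Big\rangle,\qquad P_G=P_G^1 .$$
Then
$$Z(G)=k^n(1-1/k)^{e(G)}P_G(1).\tag{1}$$
Let $\mathcal E_\gamma=\{z\in\mathbb C:|z|+|1-z|<1+\gamma\}$, an open ellipse around $[0,1]$, and write $\|f\|_U=\sup_U|f|$.

**Theorem 4.** *There is an ellipse $U=\mathcal E_\gamma$, $\gamma>0$, with the following property. For every $r$ there are $C_r,c_r>0$ such that, for all $n$, all $s\ge1$ and every deterministic $\Phi:[k]^n\to[0,1]$,*
$$\Pr\big[\|P_G^\Phi\|_U>s\big]\le C_r\,(s^{-r}+e^{-c_rn}).$$

It is essential that $U$ does not depend on $r$.

**Sources of ideas.** Counting by analytic continuation is due to Barvinok [5], and computing the coefficients from connected subgraphs to Patel and Regts [16]. Complex second moments were used for random instances in [12, 6]. In [7] they are combined with an exponential overlap bound and a truncation, and the case $r=2$ of Proposition 7 plays the same role here. Comparing planted and unplanted models through concentration goes back to [1].

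The main new steps are an induction on the number of replicas that needs only Fact A (Section 3), and the passage to a single ellipse for all moments (Section 4).

## 2. Preliminaries

Let $e_1,e_2,\dots$ be independent uniform elements of $[n]^2$. For $m=O(n)$, the first $m$ of them form a simple graph with probability $\prod_{i<m}(1-1/n-2i/n^2)=\Omega(1)$. Conditioned on this, they form the uniform random graph $G(n,m)$.

### 2.1 Overlaps

Let $v_1,\dots,v_k\in\mathbb R^h$ be unit vectors forming a regular simplex, so that $\psi(x,x')=-v_x\cdot v_{x'}$. For a tuple of assignments $\boldsymbol\sigma=(\sigma^1,\dots,\sigma^r)$ and $\emptyset\ne J\subseteq[r]$, put
$$R_J=\frac1n\sum_{i=1}^n\bigotimes_{j\in J}v_{\sigma^j_i},\qquad W=W(\boldsymbol\sigma)=\big(h^{|J|/2}R_J\big)_{J\ne\emptyset}.$$
All vector norms are Euclidean. For a uniform pair $e$,
$$\mathbb E\prod_{j\in J}\psi_e(\sigma^j)=(-1)^{|J|}|R_J|^2.$$
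Hence, with $z_J=\prod_{j\in J}z_j$,
$$\mathbb E\prod_{j=1}^r(1+z_j\psi_e(\sigma^j))=1+\Xi,\qquad \Xi=\sum_{J\neq\emptyset}(-1)^{|J|}z_J|R_J|^2.\tag{2}$$
If all $|z_j|\le h$, then $|\Xi|\le|W|^2$. If $r=1$ and $z_1\in[0,1]$, then (2) lies in $[0,1]$.

Let $\rho$ be the empirical distribution of $(\sigma_i^1,\dots,\sigma_i^r)$, $i\in[n]$. The identity $1+h\,v_x\cdot v_{x'}=k\mathbf 1\{x=x'\}$ gives $1+|W|^2=k^r\|\rho\|_2^2$. By Cauchy–Schwarz,
$$\|\rho-\text{uniform}\|_1\le|W|.\tag{3}$$

For a uniform colour $x$, the vector $v_x$ has mean $0$ and covariance $I/h$. So under $\langle\cdot\rangle$, the vector $W$ is the average of $n$ independent, identically distributed, bounded, centred vectors with identity covariance. In particular, $\langle\mathbf 1\{|W|>\beta\}\rangle$ is exponentially small for fixed $\beta>0$.

**Lemma 5.** *For $r\ge1$ and $\lambda'\in(0,1)$ there are $\eta,c,C>0$ such that, for all $n$ and all $\beta\ge0$,*
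$$\big\langle e^{\lambda'n|W|^2/2}\,\mathbf 1\{\beta\le|W|\le\eta\}\big\rangle\le Ce^{-c\beta^2n}.$$

*Proof.* Fix $\lambda''$ and $t>0$ with $\lambda'<\lambda''<t^2<1$. Choose finitely many unit vectors such that every vector $w$ has inner product at least $t|w|$ with one of them. If $\eta$ is small, Bernstein's inequality in these directions gives, for $0\le s\le\eta$,
$$\langle\mathbf 1\{|W|\ge s\}\rangle\le C\exp\Big(-\frac{nt^2s^2}{2+O(s)}\Big)\le Ce^{-\lambda''ns^2/2}.$$
The shell $j\le n(|W|^2-\beta^2)<j+1$ therefore contributes $O(e^{-(\lambda''-\lambda')(n\beta^2+j)/2})$. Sum over $j\ge0$. ∎

### 2.2 A rough lower bound

For a finite index set $A$, put
$$w_A(\sigma)=\prod_{i\in A}(1+\psi_{e_i}(\sigma))\ge0,\qquad Y_A=\langle w_A\rangle .$$
By (2), $\mathbb Ew_A(\sigma)\le1$, and so $\mathbb EY_A\le1$. Call a tuple $\mathbf A=(A_1,\dots,A_r)$ *$D$-admissible* if every $A_j$ is contained in $\{1,\dots,\lfloor Dn/2\rfloor\}$.

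**Lemma 6.** *Fix $r$ and $0<D<d_{\rm cond}$. Uniformly over $D$-admissible $\mathbf A$, with probability $\Omega(1)$ we have $\min_jY_{A_j}\ge e^{-o(n)}$.*

*Proof.* Apply Fact A at some $D'\in(D,d_{\rm cond})$ and condition on the number of edges. By (1), there is $m=m(n)\in[Dn/2,D'n]$ such that $P_{G(n,m)}(1)\ge e^{-o(n)}$ with probability at least $1/2$. Hence $Y_{[m]}\ge e^{-o(n)}$ with probability $\Omega(1)$.

For $A\subseteq[m]$ we have $\mathbb E[Y_{[m]}\mid (e_i)_{i\in A}]\le Y_A$. Markov's inequality gives $\Pr[Y_{[m]}>nY_A]\le1/n$. Take a union bound over $A_1,\dots,A_r$. ∎

## 3. Exponential bounds for any number of replicas

Put $w_{\mathbf A}(\boldsymbol\sigma)=\prod_jw_{A_j}(\sigma^j)$. Split $\prod_jY_{A_j}$ into a near part and a far part:
$$N^\eta_{\mathbf A}=\langle w_{\mathbf A}\mathbf 1\{|W|\le\eta\}\rangle,\qquad F^\eta_{\mathbf A}=\langle w_{\mathbf A}\mathbf 1\{|W|>\eta\}\rangle .$$
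Let $T^\theta_{\mathbf A}$ be the indicator that $Y_{A_j}\le e^{\theta n}$ for all $j$.

A quantity is *negligible* if, for some $c>0$, it is at most $e^{-cn}$ for all large $n$, uniformly over $D$-admissible $\mathbf A$. The constant $c$ may depend on all fixed parameters.

**Proposition 7.** *For every $r\ge0$ and every $0<D<d_{\rm cond}$, the following hold.*

- **(F$_r$)** *For every $\eta>0$ there is $\theta>0$ such that $\mathbb E[F^\eta_{\mathbf A}T^\theta_{\mathbf A}]$ is negligible.*
- **(N$_r$)** *For every $\theta>0$ there is $\beta>0$ such that $\mathbb E[N^\beta_{\mathbf A}(1-T^\theta_{\mathbf A})]$ is negligible.*

Decreasing $\theta$ in (F$_r$), or $\beta$ in (N$_r$), preserves the bound with the same $c$.

*Proof.* We use induction on $r$, for all $D$ at once. For $r=0$ we have $F=0$ and $N=T=1$, so both statements hold.

**Step 1: (F$_{r-1}$) and (N$_{r-1}$) imply (F$_r$).**

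The idea is that fresh edges can detect any correlation between the last replica and the others.

Write $\mathbf A=(\mathbf A',B)$ and $\boldsymbol\sigma=(\boldsymbol\sigma',\tau)$. Fix $D'\in(D,d_{\rm cond})$. Let $S$ be the set of integers in $(Dn/2,D'n/2]$, so that $|S|=\Theta(n)$. Put $\xi=\eta^2/(8(2k)^r)$, and fix $\alpha>0$ such that
$$2e^{-\xi^2|S|/2}\le e^{-r\alpha n}\quad\text{for large }n.$$
We shall choose first $\beta\le\min(1/2,\eta/2,\sqrt\xi)$, and then $\theta$. The tuples with $|W(\boldsymbol\sigma)|>\eta$ are covered by three classes:

1. $|W(\boldsymbol\sigma')|>\beta$;
2. $|W(\tau)|>\beta$;
3. $|W(\boldsymbol\sigma')|\le\beta$, $|W(\tau)|\le\beta$ and $|W(\boldsymbol\sigma)|>\eta$.

The contributions of the first two classes to $\mathbb E[F^\eta_{\mathbf A}T^\theta_{\mathbf A}]$ are at most
$$e^{\theta n}\,\mathbb E[F^\beta_{\mathbf A'}T^\theta_{\mathbf A'}]\qquad\text{and}\qquad e^{(r-1)\theta n}\langle\mathbf 1\{|W(\tau)|>\beta\}\rangle .$$
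For any fixed $\beta$, both are negligible once $\theta$ is small. For the first this uses (F$_{r-1}$).

Now fix a tuple in the third class. Then
$$\sum_{\emptyset\ne J\subseteq[r-1]}h^{|J|+1}|R_{J\cup\{r\}}|^2=|W(\boldsymbol\sigma)|^2-|W(\boldsymbol\sigma')|^2-|W(\tau)|^2\ge\eta^2/2 .$$
So some $J$ has $|R_{J\cup\{r\}}|^2\ge\eta^2/(2k^r)$. For $I\subseteq[r-1]$ let
$$g_I(e)=\prod_{j\in I}(1+\psi_e(\sigma^j)),\qquad x_I=\mathbb E[g_I(e)\psi_e(\tau)]=\sum_{J\subseteq I}(-1)^{|J|+1}|R_{J\cup\{r\}}|^2 .$$
By Möbius inversion, each $|R_{J\cup\{r\}}|^2$ is a signed sum of at most $2^{r-1}$ of the $x_I$. Hence some $I$ has $|x_I|\ge8\xi$.

By (2), $|\mathbb Eg_I-1|\le\beta^2$. So if $e$ is drawn with density proportional to this $g_I$, the mean of $\psi_e(\tau)$ has absolute value at least $4\xi$. For uniform $e$, the mean has absolute value at most $|W(\tau)|^2\le\xi$.

Let $\mathcal D(\tau)$ be the event that $|\sum_{i\in S}\psi_{e_i}(\tau)|\ge2\xi|S|$. By Hoeffding's inequality,
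$$\Pr[\mathcal D(\tau)]\le e^{-r\alpha n}\qquad\text{whenever }|W(\tau)|\le\beta.\tag{4}$$
If instead the edges indexed by $S$ are drawn independently with density proportional to $g_I$, then $\mathcal D(\tau)$ has probability at least $1/2$ for large $n$. Since $(\mathbb Eg_I)^{|S|}\ge e^{-2\beta^2|S|}$, every tuple in the third class satisfies
$$1\le2e^{2\beta^2|S|}\sum_{I\subseteq[r-1]}\mathbb E\Big[\mathbf 1_{\mathcal D(\tau)}\prod_{j\in I}w_S(\sigma^j)\Big].\tag{5}$$

Let $\mathbf A^I$ be the $D'$-admissible $(r-1)$-tuple obtained from $\mathbf A'$ by adding $S$ to $A_j$ for each $j\in I$. Define
$$X=\mathbf 1\{Y_B\le e^{\theta n}\}\,\big\langle w_B(\tau)\,\mathbf 1\{|W(\tau)|\le\beta\}\,\mathbf 1_{\mathcal D(\tau)}\big\rangle .$$
Then $0\le X\le e^{\theta n}$. The edges indexed by $S$ are independent of the others, so (4) gives $\mathbb EX\le e^{-r\alpha n}$.

Multiply (5) by $\mathbb E[w_{\mathbf A}(\boldsymbol\sigma)\mathbf 1\{Y_B\le e^{\theta n}\}]$, use the same independence, and average over tuples. The contribution of the third class is then at most
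$$2e^{2\beta^2|S|}\sum_I\mathbb E[N^\beta_{\mathbf A^I}X].\tag{6}$$

Apply (N$_{r-1}$) at $D'$ with parameter $\alpha$. It gives $\beta_0,c>0$ such that $\mathbb E[N^\beta_{\mathbf A^I}(1-T^\alpha_{\mathbf A^I})]\le e^{-cn}$ for all $\beta\le\beta_0$. When $T^\alpha_{\mathbf A^I}=1$, we have $N^\beta_{\mathbf A^I}\le e^{(r-1)\alpha n}$. Therefore
$$\mathbb E[N^\beta_{\mathbf A^I}X]\le e^{-\alpha n}+e^{(\theta-c)n}.$$

Neither $\alpha$ nor $c$ depends on $\beta$ or $\theta$. Choose $\beta\le\beta_0$ so small that $2\beta^2|S|\le\min(\alpha,c)n/4$. Then choose $\theta\le c/4$ small enough for the first two classes. Now (6) is negligible too, which proves (F$_r$).

**Step 2: (F$_r$) implies (N$_r$).**

Fix $\theta>0$ and $j\in[r]$, and put $M=\lfloor Dn/2\rfloor$. It suffices to find $\beta$ such that $\mathbb E[N^\beta_{\mathbf A}\mathbf 1\{Y_{A_j}>e^{\theta n}\}]$ is negligible.

Choose $t\in(0,1)$ with $t^{-D/2}\le e^{\theta/2}$, and put
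$$f=\log\Big\langle\prod_{i\in A_j}(1+t\psi_{e_i}(\sigma))\Big\rangle .$$
This function of the edges has four properties.

- Since $1+t\psi\ge t(1+\psi)$, the event $Y_{A_j}>e^{\theta n}$ implies $f>\theta n/2$.
- By (2), $\mathbb Ee^f\le1$.
- Changing one edge changes $f$ by at most $\Lambda=\log(2/(1-t))$.
- Relabelling the vertices does not change $f$.

Let $\beta\le1/2$, and call $\boldsymbol\sigma$ *near* if $|W(\boldsymbol\sigma)|\le\beta$. For near $\boldsymbol\sigma$, let $\nu_{\boldsymbol\sigma}$ be the law of $(e_1,\dots,e_M)$ with density proportional to $w_{\mathbf A}(\boldsymbol\sigma)$. It is a product measure, and by (2) its normalising constant $\mathbb Ew_{\mathbf A}(\boldsymbol\sigma)$ is at most $e^{\beta^2M}$. So for any event $\mathcal B$ depending on these edges,
$$\mathbb E[N_{\mathbf A}^\beta\mathbf 1_{\mathcal B}]\le e^{\beta^2M}\max_{\boldsymbol\sigma\text{ near}}\nu_{\boldsymbol\sigma}(\mathcal B).\tag{7}$$
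Write $\nu_{\boldsymbol\sigma}f$ for the mean of $f$ under $\nu_{\boldsymbol\sigma}$. McDiarmid's inequality gives $c>0$, independent of $\beta$, such that for large $n$
$$\nu_{\boldsymbol\sigma}\big(|f-\nu_{\boldsymbol\sigma}f|\ge\theta n/8\big)\le e^{-2cn}.\tag{8}$$

Next we compare the means for two near tuples. By (3), after relabelling the vertices of one tuple, the two differ on at most $\beta n$ vertices. For each edge, the two unnormalised densities take values in $[0,2^r]$, have mean at least $1/2$, and agree outside a set of measure $2\beta$. So the two laws of that edge are within total variation distance $2^{r+2}\beta$. Coupling edge by edge shows that the two means of $f$ differ by at most $2^{r+2}\beta\Lambda M$.

Fix $\beta$ so small that $2^{r+2}\beta\Lambda M\le\theta n/8$ and $\beta^2M\le cn$. If every near tuple has $\nu_{\boldsymbol\sigma}f\le3\theta n/8$, then (7) and (8) give the required bound $e^{-cn}$.

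Otherwise every near tuple has $\nu_{\boldsymbol\sigma}f\ge\theta n/4$. Then (7) and (8) give
$$\mathbb E[N^\beta_{\mathbf A}\mathbf 1\{f\le\theta n/8\}]\le e^{-cn}.\tag{9}$$
We show that this is impossible for large $n$.

Apply (F$_r$) with $\eta=\beta$, obtaining some $\theta'>0$. Since $\Pr[T^{\theta'}_{\mathbf A}=0]\le re^{-\theta'n}$, Markov's inequality shows that $F^\beta_{\mathbf A}\le e^{-\Omega(n)}$ with probability $1-o(1)$. Since $\mathbb Ee^f\le1$, we also have $f\le\theta n/8$ with probability $1-o(1)$.

By Lemma 6, $N^\beta_{\mathbf A}+F^\beta_{\mathbf A}=\prod_iY_{A_i}\ge e^{-o(n)}$ with probability $\Omega(1)$. So the left side of (9) is at least $e^{-o(n)}$, uniformly in $\mathbf A$. This is a contradiction. ∎

## 4. Proof of Theorem 4

Fix $D\in(d,d_{\rm cond})$. By Fact B, $D<h^2$. The ellipses $\mathcal E_\gamma$ shrink to $[0,1]$ as $\gamma\to0$, so we can fix $\gamma_0>0$ and $\lambda<1$ with
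$$|z|\le1.1,\qquad D|z|^2\le\lambda h^2,\qquad -D\operatorname{Re}z\le\lambda h\qquad(z\in\mathcal E_{\gamma_0}).\tag{10}$$

We have $e(G)\le Dn/2$ except with exponentially small probability. By conditioning on simplicity, it suffices to prove the tail bound for
$$P(z)=\Big\langle\Phi(\sigma)\prod_{i\le m}(1+z\psi_{e_i}(\sigma))\Big\rangle,$$
uniformly in $m\le Dn/2$ and $\Phi$. We may assume that $r\ge2$ is even and $n$ is large.

**Step 1: the near part is bounded on a fixed ellipse.**

Let $z_1,\dots,z_r\in\mathcal E_{\gamma_0}$. In (2), bound the terms with $|J|=1$ by the last inequality of (10), and the other terms by the first two. This gives $D\operatorname{Re}\Xi\le\lambda|W|^2$.

Put $\lambda'=(1+\lambda)/2$. We have $|1+\Xi|\le\exp(\operatorname{Re}\Xi+|\Xi|^2/2)$ and $|\Xi|\le|W|^2$. So we can fix $\eta=\eta(r)>0$ such that Lemma 5 applies and
$$|1+\Xi|\le e^{\lambda'|W|^2/D}\qquad\text{whenever }|W|\le\eta.\tag{11}$$
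Write $\Phi^{\otimes r}=\prod_j\Phi(\sigma^j)$, and define the polynomial
$$\mathcal N_r(z_1,\dots,z_r)=\big\langle\Phi^{\otimes r}\,(1+\Xi)^m\,\mathbf 1\{|W|\le\eta\}\big\rangle .$$
By (11) and Lemma 5 with $\beta=0$,
$$|\mathcal N_r|\le C_r\quad\text{on }\mathcal E_{\gamma_0}^{\,r}.\tag{12}$$

For $D$-admissible $\mathbf A$, apply (11) to each edge $i$ with $z_j=\mathbf 1\{i\in A_j\}$. This gives $\mathbb Ew_{\mathbf A}(\boldsymbol\sigma)\le e^{\lambda'n|W|^2/2}$ when $|W|\le\eta$. By Lemma 5,
$$\mathbb E[N_{\mathbf A}^\eta-N_{\mathbf A}^\beta]\ \text{ is negligible for each fixed }\beta\in(0,\eta].\tag{13}$$

**Step 2: truncation.**

Since $1+z\psi=(1-z)+z(1+\psi)$,
$$P(z)=\sum_{A\subseteq[m]}\pi_A(z)\langle\Phi w_A\rangle,\qquad \pi_A(z)=z^{|A|}(1-z)^{m-|A|}.$$
On $\mathcal E_\gamma$ we have $\sum_A|\pi_A(z)|=(|z|+|1-z|)^m\le e^{\gamma m}$.

Take $\theta$ from (F$_r$) for our $\eta$, and then $\beta\le\eta$ from (N$_r$) for this $\theta$. Define
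$$\tilde Y_A=\langle\Phi w_A\rangle\mathbf 1\{Y_A\le e^{\theta n}\},\qquad\tilde P(z)=\sum_A\pi_A(z)\tilde Y_A .$$
Because $0\le\Phi\le1$,
$$\Big|\prod_j\tilde Y_{A_j}-\big\langle\Phi^{\otimes r}w_{\mathbf A}\mathbf 1\{|W|\le\eta\}\big\rangle\Big|\le F^\eta_{\mathbf A}T^\theta_{\mathbf A}+N^\beta_{\mathbf A}(1-T^\theta_{\mathbf A})+(N^\eta_{\mathbf A}-N^\beta_{\mathbf A}).\tag{14}$$
By Proposition 7 and (13), the right side has negligible expectation.

The quantity $\mathbb E[Y_A\mathbf 1\{Y_A>e^{\theta n}\}]$ is also negligible. Indeed, (N$_1$) handles its near part for some $\beta'>0$, and its far part is at most $\langle\mathbf 1\{|W(\sigma)|>\beta'\}\rangle$.

Now sum these two estimates against $\prod_j\pi_{A_j}(z_j)$ and $\pi_A(z)$, respectively. By (2), $\sum_{\mathbf A}\prod_j\pi_{A_j}(z_j)\,\mathbb Ew_{\mathbf A}=(1+\Xi)^m$. On $\mathcal E_\gamma$ the errors grow by a factor of at most $e^{r\gamma m}$. So there are $\gamma_r\in(0,\gamma_0]$ and $c_r>0$ such that, for $z,z_1,\dots,z_r\in\mathcal E_{\gamma_r}$,
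$$\Big|\mathbb E\prod_{j=1}^r\tilde P(z_j)-\mathcal N_r(z_1,\dots,z_r)\Big|\le e^{-c_rn},\qquad\mathbb E|P(z)-\tilde P(z)|\le e^{-c_rn}.\tag{15}$$
Take $r=2$ and $z_2=\bar z_1$. Then (12), (15) and Cauchy–Schwarz give
$$\mathbb E|P(z)|\le C\qquad(z\in\mathcal E_{\gamma_2}).\tag{16}$$

**Step 3: one ellipse for all $r$.**

The widths $\gamma_r$ may tend to $0$. We therefore use (15) only to read off Taylor coefficients.

Let $\chi$ be the conformal map from the unit disc onto $\mathcal E_{\gamma_2}$ with $\chi(0)=0$ and $\chi'(0)>0$. By symmetry it has real Taylor coefficients. Put $U=\mathcal E_{\gamma_2/2}$. Then $U\subseteq\chi(\{|w|\le t\})$ for some $t<1$ that does not depend on $r$.

Let $q_j$ and $\tilde q_j$ be the Taylor coefficients of $P\circ\chi$ and $\tilde P\circ\chi$. They are real. By (16) and Cauchy's formula, $\mathbb E|q_j|\le C$ for all $j$.

Choose $\varrho\in(0,1)$ with $\chi(\{|w|\le\varrho\})\subseteq\mathcal E_{\gamma_r}$. The number $\mathbb E\tilde q_j^{\,r}$ is the coefficient of $w_1^j\cdots w_r^j$ in $\mathbb E\prod_i\tilde P(\chi(w_i))$. Apply Cauchy's estimate to the main term on the unit polydisc, using (12). Apply it to the errors at radius $\varrho$, using (15). This gives
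$$\mathbb E\tilde q_j^{\,r}\le C_r+e^{-c_rn}\varrho^{-rj},\qquad\mathbb E|q_j-\tilde q_j|\le e^{-c_rn}\varrho^{-j}.$$

Choose $c'>0$ with $\varrho^{-rc'}\le e^{c_r/2}$. Then $\|P\|_U\le S_1+S_2$, where
$$S_1=\sum_{j\le c'n}|\tilde q_j|t^j,\qquad S_2=\sum_{j\le c'n}|q_j-\tilde q_j|t^j+\sum_{j>c'n}|q_j|t^j .$$
Since $r$ is even, Minkowski's inequality gives $\mathbb ES_1^r=O_r(1)$. Also $\mathbb ES_2\le e^{-\Omega_r(n)}$. Markov's inequality, applied to $S_1^r$ and to $S_2$, completes the proof. ∎

## 5. Short cycles

### 5.1 The flow expansion

Put $u=-z/h$, and identify the colours with $\mathbb Z_k$. Then
$$1+z\psi(x,x')=1+u\sum_{y\in\mathbb Z_k\setminus\{0\}}e^{2\pi \mathrm{i}\,y(x-x')/k}.$$
Orient the edges of a graph $F$, expand the product, and average over the colours. This gives the classical expansion
$$P_F(z)=\sum_{\phi}u^{|\operatorname{supp}\phi|},\tag{17}$$
where $\phi$ ranges over the $\mathbb Z_k$-flows of $F$. There are $k^{\nu(F)}$ flows, where $\nu(F)$ is the dimension of the cycle space.

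Every edge in the support of a flow lies on a cycle inside that support. So deleting bridges does not change $P_F$. Also, $P_F$ is multiplicative over components, and it equals $1+hu^\ell$ for an $\ell$-cycle.

**Lemma 8.** *Let $F$ be a simple graph and $\nu=\nu(F)$. Then $|P_F(z)|\le k^\nu$ for $|z|\le h$. If $F$ is $k$-colourable, then $P_F(1)\ge k^{-3\nu}$.*

*Proof.* The first claim follows from (17). For the second, use induction on $\nu$. Delete all bridges and then all isolated vertices. This changes neither $P_F$ nor $\nu$.

Suppose a vertex $x$ of degree two remains. It lies on a cycle, so $\nu(F-x)<\nu$. Since $Z(F)\ge(k-2)Z(F-x)$,
$$P_F(1)\ge\frac{k(k-2)}{h^2}P_{F-x}(1)\ge\frac34P_{F-x}(1),$$
and the induction hypothesis applies.

Otherwise all remaining degrees are at least three. Then at most $2\nu$ vertices remain, and $P_F(1)\ge k^{-2\nu}$ by (1). ∎

### 5.2 The graph of short cycles

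Put $\Gamma=e^2(d+1)$, $a_0=1/(8\log\Gamma)$ and $L=\lfloor a_0\log n\rfloor$. Thus $\Gamma^L\le n^{1/8}$. Call a cycle *short* if its length is at most $L$.

Let $H$ be as in Theorem 2. Let $X_\ell$ count the components of $H$ that are $\ell$-cycles. Let $H_*$ be the union of the components that are neither cycles nor isolated vertices. By (17),
$$P_G\equiv P_H=P_{H_*}\prod_{\ell=3}^L(1+hu^\ell)^{X_\ell}\pmod{z^{L+1}}.\tag{18}$$

The *excess* of a graph is its number of edges minus its number of vertices. Write $\operatorname{ex}$ for the excess of $H_*$. Every component of $H_*$ has excess at least one, so $\nu(H_*)\le2\operatorname{ex}$.

**Lemma 9.** *For each fixed integer $K\ge1$, $\Pr[\operatorname{ex}\ge K]=O(n^{-K/2})$.*

*Proof.* Build $H_*$ one component at a time. Start each component with a short cycle. Then repeatedly add a short cycle that meets the current graph but is not contained in it. Each such addition increases the excess, and each component needs at least one.

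So if $\operatorname{ex}\ge K$, some union of at most $2K$ short cycles has excess at least $K$. Then some set of $v\le2KL$ vertices spans at least $v+K$ edges. This has probability at most
$$\sum_{v\le2KL}\binom nv\binom{\binom v2}{v+K}\Big(\frac dn\Big)^{v+K}\le\sum_{v\le2KL}\Gamma^v\Big(\frac{edv}{2n}\Big)^K=O(n^{-K/2}).\qquad∎$$

On the ellipse $U$ of Theorem 4, (10) gives
$$|u|\le0.55,\qquad d|u|^2\le\lambda,\qquad\operatorname{Re}(1-du)\ge1-\lambda,\qquad h|u|^\ell\le\tfrac12\ \ (\ell\ge3).\tag{19}$$
Using principal logarithms, we may therefore define a holomorphic function on $U$ by
$$g(z)=\sum_{\ell=3}^LX_\ell\log(1+hu^\ell)-\frac h2\Big[\log(1-du)+\sum_{\ell=1}^L\frac{(du)^\ell}\ell\Big].$$
The bracket vanishes to order $L+1$ at $z=0$. So (18) gives
$$P_Ge^{-g}\equiv P_{H_*}\pmod{z^{L+1}},\qquad e^{g(1)}P_{H_*}(1)=\kappa_LP_H(1).\tag{20}$$

**Lemma 10.** *For all fixed $K,T\ge1$ there is $C$ such that, for large $n$ and all $s\ge0$,*
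$$\Pr[\operatorname{ex}<K,\ \|g\|_U>s]\le Ce^{-Ts}.$$

*Proof.* Put
$$\mu_\ell=\frac{d^\ell}{2\ell},\qquad\Delta=\max_{3\le\ell\le L}\frac{|X_\ell-\mu_\ell|}{\ell(1+\sqrt{\mu_\ell})}.$$
Rearranging the definition of $g$,
$$g=\sum_{\ell=3}^L(X_\ell-\mu_\ell)\log(1+hu^\ell)+\sum_{\ell=3}^L\mu_\ell\big[\log(1+hu^\ell)-hu^\ell\big]-\frac h2\Big[\log(1-du)+du+\frac{(du)^2}2\Big].$$
For $|x|\le1/2$ we have $|\log(1+x)|\le2|x|$ and $|\log(1+x)-x|\le|x|^2$. So (19) gives $\|g\|_U\le C'(1+\Delta)$, where $C'$ depends only on $k$ and $d$. As $T$ is arbitrary, it suffices to prove the stated tail bound for $\Delta$.

*Upper tail.* The cycles counted by $X_\ell$ are disjoint, so $\mathbb E\binom{X_\ell}j\le\mu_\ell^j/j!$. Hence $\mathbb Ee^{t(X_\ell-\mu_\ell)}\le\exp(\mu_\ell(e^t-1-t))$ for $t\ge0$. Taking $t=T/(1+\sqrt{\mu_\ell})$ gives
$$\Pr\big[X_\ell>\mu_\ell+s\ell(1+\sqrt{\mu_\ell})\big]\le\exp(T^2e^T-Ts\ell).$$

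*Lower tail.* Let $X_\ell^+$ count all $\ell$-cycles of $G$. For large $n$ we have $\mu_\ell-1\le\mathbb EX_\ell^+\le\mu_\ell$ for all $3\le\ell\le L$.

We bound the expected number of ordered pairs of distinct $\ell$-cycles that share an edge. Given the first cycle, there are at most $2^\ell$ choices for the set of shared edges. If this set has $i$ edges forming $j\ge1$ paths, there are at most $(2\ell)^jn^{\ell-i-j}$ choices for the second cycle. Its other edges are present with probability $(d/n)^{\ell-i}$. So the expected number of pairs is at most
$$\mu_\ell\,2^\ell(d+1)^\ell\cdot 2\ell/n\le\Gamma^{3L}/n\le1.$$
Janson's inequality [14, Theorem 2.14] therefore gives $\Pr[X^+_\ell\le\mathbb EX^+_\ell-x]\le\exp(-x^2/(2(\mu_\ell+1)))$. In particular,
$$\Pr\big[X_\ell^+<\mu_\ell-1-s\ell(1+\sqrt{\mu_\ell})\big]\le e^{-s^2\ell^2/2}\le e^{T^2/2-Ts\ell}.$$

If $\operatorname{ex}<K$, then $H_*$ contains at most $4^K$ cycles, so $X_\ell\ge X_\ell^+-4^K$. Summing both tails over $\ell$ gives, for $s\ge1$,
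$$\Pr[\operatorname{ex}<K,\ \Delta>s+4^K+1]=O(e^{-Ts}).\qquad∎$$

### 5.3 Proof of Theorem 2

Map $U$ conformally onto the unit disc, sending $0$ to $0$. Let $\vartheta\in(0,1)$ be the modulus of the image of $1$. By Schwarz's lemma, a bounded holomorphic function $f$ on $U$ that vanishes to order at least $L+1$ at $0$ satisfies
$$|f(1)|\le\vartheta^{L+1}\|f\|_U\le n^{-4a}\|f\|_U,\qquad a:=\tfrac14\min\{1,a_0\log(1/\vartheta)\}.$$

Fix an integer $b\ge1$ and put $K=2b$. Note that $a$ does not depend on $b$. By Theorem 4 and Lemmas 9 and 10, with probability $1-O(n^{-b})$,
$$\|P_G\|_U\le n^a,\qquad\operatorname{ex}<K,\qquad\|g\|_U\le a\log n.\tag{21}$$
Assume (21) and let $n$ be large. By (20) and Lemma 8,
$$|P_G(1)e^{-g(1)}-P_{H_*}(1)|\le n^{-4a}(n^{2a}+k^{2K})\le2n^{-2a}.$$

If $H_*$ is not $k$-colourable, then $P_G(1)=P_{H_*}(1)=0$. Otherwise $P_{H_*}(1)\ge k^{-6K}$ by Lemma 8. In both cases,
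$$P_G(1)=(1\pm n^{-a})\,e^{g(1)}P_{H_*}(1).\tag{22}$$
By (1) and (20), this is the formula of Theorem 2. Since $b$ was arbitrary, it holds with probability $1-n^{-\omega(1)}$. ∎

The algorithm needs the following consequence.

**Lemma 11.** *Uniformly in $x>0$, $\Pr[0<P_G(1)<x]\le Cx+n^{-\omega(1)}$. For $x\le n^{-1/2}$, the probability is $n^{-\omega(1)}$.*

*Proof.* Under (21), for large $n$, either $P_G(1)=0$ or $P_G(1)\ge\frac12k^{-6K}n^{-a}\ge n^{-1/2}$. This proves the second claim.

Now let $n^{-1/2}<x<1/2$. By Lemma 9 with $K=1$, the graph $H_*$ is empty except with probability $O(x)$. If $H_*$ is empty and (22) holds, then $P_G(1)<x$ forces $g(1)<\log(2x)$. By Lemma 10 with $K=T=1$, this has probability $O(x)$. For $x\ge1/2$ the bound is trivial. ∎

### 5.4 Proof of Corollary 3

Let $x_0=(k+1)(k-2)/2$, the excess of $K_{k+1}$. Take $b=x_0+1$ in (21). On that event, (22) shows that $G$ is $k$-colourable if and only if $H_*$ is.

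If $H_*$ is not $k$-colourable, it contains a subgraph of minimum degree at least $k$. Since $\nu(H_*)\le2K$, this subgraph has at most $4K$ vertices.

Any graph of minimum degree at least $k$, other than $K_{k+1}$, has $v\ge k+2$ vertices. Its excess is an integer that is at least $v(k-2)/2>x_0$. So the expected number of such subgraphs of bounded size in $G$ is $O(n^{-x_0-1})$. This bound also covers unions of two distinct copies of $K_{k+1}$. By the Bonferroni inequalities,
$$\Pr[Z(G)=0]=\binom n{k+1}(d/n)^{\binom{k+1}2}+O(n^{-x_0-1}).\qquad∎$$

## 6. The algorithm

### 6.1 Computing low-order coefficients

Let $\operatorname{con}_j(G)$ be the number of connected sets of $j$ edges in $G$.

**Lemma 12.** *There is $C_0$ such that $\mathbb E\operatorname{con}_j(G)\le nC_0^j$ for all $j\ge1$.*

*Proof.* Such a set spans $v\le\min(j+1,n)$ vertices. Choose these vertices, a spanning tree on them, and any set of further edges. For given $v$, the expected number of choices present in $G$ is at most
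$$\binom nv v^{v-2}(d/n)^{v-1}(1+d/n)^{v^2/2}\le n\,e^vd^{v-1}e^{dv/2}.$$
Sum over $v$. ∎

**Lemma 13.** *The coefficients of $P_G$ up to degree $\ell$ can be computed exactly in time*
$$e^{O(\ell)}\Big(n+\sum_{j\le\ell}\operatorname{con}_j(G)\Big).$$
*The same holds for $P_G^\Phi$ when $\Phi$ is the indicator that a bounded set of vertices receives prescribed colours.*

*Proof.* Fix the prescribed colours, if any, and let all other colours be independent and uniform. For an edge set $F$, let $p_F(z)$ be the mean of $\prod_{e\in F}(1+z\psi_e)$ under this product measure. Then $P^\Phi_G$ is $p_{E(G)}$ times a known power of $k$.

Since $p_F(0)=1$, we can define formal power series
$$\phi_F=\sum_{F'\subseteq F}(-1)^{|F\setminus F'|}\log p_{F'}.$$
Möbius inversion gives $\log p_{E(G)}=\sum_F\phi_F$. As $\log p_F$ is additive over components, $\phi_F=0$ unless $F$ is connected.

If each edge has its own variable $z_e$, then $\phi_F$ vanishes whenever some $z_e$ with $e\in F$ is zero. Hence $z^{|F|}$ divides $\phi_F$. So only connected sets of at most $\ell$ edges matter modulo $z^{\ell+1}$.

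List these sets in order of size, by adding one adjacent edge at a time and removing duplicates by radix sort. Each set of size $j$ arises from at most $j$ smaller sets. Each scanned edge either belongs to the current set or extends it. So the listing takes time $\ell^{O(1)}(n+\sum_{j\le\ell}\operatorname{con}_j(G))$.

For each listed $F$, compute $\phi_F$ modulo $z^{\ell+1}$ by brute force in time $e^{O(\ell)}$. All these coefficients have the common denominator $\ell!\,(k^{\ell+1}h^\ell)^\ell$. Finally, sum the series and exponentiate modulo $z^{\ell+1}$. Every number involved occupies $\ell^{O(1)}$ words. ∎

### 6.2 Continuation to $z=1$

Following [5, §2.2], fix a polynomial $\varphi$ with rational coefficients and a radius $R>1$ such that
$$\varphi(0)=0,\qquad\varphi(1)=1,\qquad\varphi(\{|w|\le R\})\subseteq U.$$

To see that these exist, take a rational $t<1$ close to $1$. The function $\log(1-tw)/\log(1-t)$ maps the closed unit disc to within distance $O(1/|\log(1-t)|)$ of $[0,1]$, and hence into $U$. By uniform convergence, so does
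$$\varphi(w)=\sum_{j=1}^J\frac{(tw)^j}j\Big/\sum_{j=1}^J\frac{t^j}j$$
for large $J$. By compactness, $\varphi$ maps a slightly larger disc into $U$ as well.

For a polynomial $P$, let $y_\ell(P)$ be the sum of the coefficients of $P\circ\varphi$ up to degree $\ell$. Since $\varphi(0)=0$, it is computable from the coefficients of $P$ up to degree $\ell$ with $\ell^{O(1)}$ arithmetic operations. Cauchy's estimate gives
$$|P(1)-y_\ell(P)|\le\|P\|_U\,\frac{R^{-\ell}}{R-1}.\tag{23}$$
We continue $P_G$ itself, so only an upper bound on $|P_G|$ is needed. The bound from Theorem 4 does not grow with $n$, which is why the running time is linear in $n$.

### 6.3 Proof of Theorem 1

**(a)** Let $B=C_1/\delta$, where $C_1$ is a large integer constant. The algorithm is as follows.

1. Choose $\ell=O(\log(1/\varepsilon\delta))$ with $BR^{-\ell}/(R-1)\le\varepsilon/(3B)$.
2. Compute $y_\ell(P_G)$ using Lemma 13.
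3. Output this number if it is at least $1/(2B)$, and output $0$ otherwise.

Consider the event that
$$\|P_G\|_U\le B,\qquad P_G(1)\notin(0,1/B),\qquad\operatorname{con}_j(G)\le Bn(2C_0)^j\ \text{ for all }j\ge1.$$
It does not depend on $\varepsilon$. By Theorem 4, Lemmas 11 and 12, and Markov's inequality, it fails with probability $O(1/B)+n^{-\omega(1)}$. For large $C_1$, this is at most $\delta+n^{-\omega(1)}$.

On this event, (23) gives $|y_\ell(P_G)-P_G(1)|\le\varepsilon/(3B)$. If $P_G(1)=0$, the output is $0$. Otherwise $P_G(1)\ge1/B$, and the output is within a factor $1\pm\varepsilon$ of $P_G(1)$. By (1), this is the required guarantee.

On the same event, the running time is $nBe^{O(\ell)}\le n(\varepsilon\delta)^{-C}$. On other inputs, stop when this budget is exhausted and output $0$.

**(b)** Each required probability equals $P_G^\Phi(1)/P_G(1)$, where $\Phi$ is one of $O(n^s)$ indicators prescribing the colours of at most $s$ vertices. With probability $1-O(n^{-b})$, the following all hold:

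- $\|P_G^\Phi\|_U\le n$ for all these $\Phi$ and for $\Phi=1$, by Theorem 4 and a union bound;
- $P_G(1)\notin(0,1/n)$, by Lemma 11;
- $\operatorname{con}_j(G)\le n^{b+1}(2C_0)^j$ for all $j$, by Lemma 12.

Suppose also that $G$ is $k$-colourable, so that $P_G(1)\ge1/n$. Use (23) and Lemma 13 with $\ell=O(\log(n/\varepsilon))$ to compute the numerator and the denominator to additive error $\varepsilon/(4n)$. Their ratio is then within $\varepsilon$ of the true probability, and the time is $(n/\varepsilon)^{O(1)}$. On other inputs we again stop when this budget is exhausted. ∎
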